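# Sums and products of partially liberated random variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $a,b$ be bounded selfadjoint random variables with an arbitrary joint distribution, and let $u$ be a unitary which is free from $\{a,b\}$. We compute the distributions of $a+ubu^*$ and of $aubu^*$. They depend on $u$ only through $\mu_u\boxtimes\mu_{u^*}$, and at the level of resolvents the conjugation by $u$ is replaced by a Möbius transformation of $b$, determined by three scalar equations. This solves Voiculescu's liberation flow for sums and products, and in particular computes the $t$-free convolutions of Benaych-Georges and Lévy. We deduce that at every positive time the liberated sum has the atoms of the free convolution and, away from a finite set, a locally bounded density. The method resembles the reduction to the even case which Nica and Speicher devised for the free commutator.

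## 1. Introduction and presentation of the results

The purpose of this paper is to describe the sum and the product of two random variables which have been moved only part of the way towards freeness.

Let $u$ be a unitary which is free from $\{a,b\}$. If $u$ is a Haar unitary, then $a$ is free from $ubu^*$, and the distribution of $a+ubu^*$ is $\mu_a\boxplus\mu_b$. Voiculescu's *liberation process* [V] reaches this situation continuously, by taking for $u$ a free unitary Brownian motion $u_t$. Benaych-Georges and Lévy [BL] started the process from classically independent $a,b$. They obtained convolutions $*_t$ and $\odot_t$ which join the classical convolutions to the free ones. They described these by a differential system for moments, worked out the symmetric Bernoulli example, and proved that there are no corresponding cumulants.

The problem of computing these distributions has been solved when $a$ and $b$ are projections; see [DHH], [CK], [IU] and, for arbitrary traces and initial position, Hamdi [H1, H2]. For other $a,b$ one can obtain numerical answers from the matrix-valued fixed point equations of [BMS], [BSTV]. To our knowledge, no counterpart of the scalar equations for $\boxplus$ and $\boxtimes$, or of the regularity theory based on them, has been available. We provide both, for all $a,b$ and for general $u$.

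Our starting point is the work of Nica and Speicher [NS] on the commutator $i(ab-ba)$ of free elements. They use a twist of non-crossing partitions to cancel all the odd free cumulants. This reduces their problem to even elements, where a diagonal structure appears and the answer is a multiplicative convolution. Our proof has two analogous steps. The first rests on the relation
$$
\begin{pmatrix}0&u\\u^*&0\end{pmatrix}\begin{pmatrix}q&0\\0&p\end{pmatrix}
=\begin{pmatrix}p&0\\0&q\end{pmatrix}\begin{pmatrix}0&u\\u^*&0\end{pmatrix}.
\tag{1.1}
$$
It yields a two-parameter family of symmetries, which we use to remove the odd terms.

**1.1 Notations.** Throughout, $\mathcal A$ is a von Neumann algebra with a faithful normal tracial state $\tau$, $\mathcal B$ is a von Neumann subalgebra, and $\mathbb E$ is the $\tau$-preserving conditional expectation onto $\mathcal B$. The unitary $u\in\mathcal A$ is $*$-free from $\mathcal B$ and is not a scalar. The open unit disc is $\mathbb D$.

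1) For a probability measure $\mu$ on the unit circle and $\zeta\in\mathbb D$, put
$$
h_\mu(\zeta)=\frac{\int s(1-\zeta s)^{-1}d\mu(s)}{\int(1-\zeta s)^{-1}d\mu(s)},\qquad
H_\mu(\zeta)=\int\frac{1+\zeta s}{1-\zeta s}\,d\mu(s)=\frac{1+\zeta h_\mu(\zeta)}{1-\zeta h_\mu(\zeta)}.
$$
The function $h_\mu$ maps $\mathbb D$ into $\mathbb D$, unless $\mu$ is a point mass. We write
$$\sigma:=\mu_u\boxtimes\mu_{u^*}.$$

2) For $p,q,\lambda\in\mathbb D$, define the (possibly constant) Möbius map $\varphi$ by
$$
\frac{\varphi(s)-p}{1-q\varphi(s)}=\lambda\,\frac{s-p}{1-qs}.
\tag{1.2}
$$
We call $(p,q,\lambda)$ *admissible* if $\varphi(\mathbb D)\subset\mathbb D$. Given such a triple and $x,y\in\mathcal B$ with $\|x\|,\|y\|<1$, put
$$
\tilde x=(x-q)(1-px)^{-1},\qquad \tilde y=(y-p)(1-qy)^{-1},\qquad R=(1-\lambda\tilde x\tilde y)^{-1}.
$$
The last inverse exists, because $\|\varphi(y)\|\le1$ by von Neumann's inequality and
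$$
1-\lambda\tilde x\tilde y=(1-pq)(1-px)^{-1}\bigl(1-x\varphi(y)\bigr)\bigl(1-q\varphi(y)\bigr)^{-1}.
\tag{1.3}
$$

**1.2 Theorem.** *Let $x,y\in\mathcal B$ with $\|x\|,\|y\|<1$.*

*i) There is exactly one $(p,q,\zeta)\in\mathbb D^3$ such that, with $\lambda=h_\sigma(\zeta)$, the triple $(p,q,\lambda)$ is admissible and*
$$
\tau(R\tilde x)=0,\qquad \tau(\tilde yR)=0,\qquad \tau(\tilde x\tilde yR)=\zeta\,\tau(R).
\tag{1.4}
$$

*ii) For this solution we have*
$$
\mathbb E\bigl[uyu^*(1-xuyu^*)^{-1}\bigr]=\varphi(y)\bigl(1-x\varphi(y)\bigr)^{-1},
\tag{1.5}
$$
$$
\tau\bigl[(1+xuyu^*)(1-xuyu^*)^{-1}\bigr]=\frac{1+pq}{1-pq}\,H_\sigma(\zeta).
\tag{1.6}
$$

The first two equations in (1.4) say that the words of odd length in $\tilde x,\tilde y$ cancel. The third is the ordinary subordination equation for a free product. Taking $x=ra$, $y=rb$ with $r$ small, we read from (1.6) the moment series of $aubu^*$, for any $a,b\in\mathcal B$.

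**1.3 Corollary.** *1) For $a,b\in\mathcal B$, the moments of $aubu^*$ depend on $u$ only through $\sigma$. If $a,b$ are selfadjoint, the same is true for the distribution of $a+ubu^*$.*

*2) Let $a,b\in\mathcal B$ be unitaries with $\tau(a(ba)^n)=\tau(b(ab)^n)=0$ for all $n\ge0$. Then*
$$\mu_{aubu^*}=\mu_{ab}\boxtimes\mu_u\boxtimes\mu_{u^*}.$$

Part 1) is the multiplicative counterpart of the cancellation in [NS]. Indeed, the even free cumulants of $b$ carry the same information as $\mu_b\boxplus\mu_{-b}$, and for $u=e^{i\varepsilon b}$ one has $a-uau^*=i\varepsilon(ab-ba)+O(\varepsilon^2)$. Part 2) is our even case.

For sums, the theorem takes the following form.

**1.4 Corollary.** *Let $a,b\in\mathcal B$ be selfadjoint, and let $G$ be the Cauchy transform of $c=a+ubu^*$. Fix $z$ with $\operatorname{Im}z>0$, and put $L=\{\xi:\operatorname{Im}\xi<\frac12\operatorname{Im}z\}$. For $\zeta\in\mathbb D$ and $\omega_1,\omega_2$ with $\operatorname{Im}\omega_j>\frac12\operatorname{Im}z$, put $\lambda=h_\sigma(\zeta)$, $F=\omega_1+\omega_2-z$, and*
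$$
\tilde a=1-\frac F{\omega_1-a},\qquad \tilde b=1-\frac F{\omega_2-b},\qquad
\frac{\phi(\xi)-z+\omega_1}{\phi(\xi)-\omega_2}=\lambda\,\frac{\xi-z+\omega_1}{\xi-\omega_2}.
$$
*There is exactly one such $(\omega_1,\omega_2,\zeta)$ for which $\phi(L)\subset L$ and (1.4) holds with $\tilde a,\tilde b$ in place of $\tilde x,\tilde y$. For this solution,*
$$
\mathbb E\bigl[(z-c)^{-1}\bigr]=\bigl(z-a-\phi(b)\bigr)^{-1},\qquad
G(z)=\frac{H_\sigma(\zeta)}{\omega_1+\omega_2-z}.
\tag{1.7}
$$
*Moreover, the quadratic polynomial $Q(\xi):=\tau[(ubu^*-\xi)(z-c)^{-1}(z-a-\xi)]$ satisfies*
$$
Q(\xi)=G(z)\,(\xi-z+\omega_1)(\xi-\omega_2).
\tag{1.8}
$$

If $\tau(u)=0$, then $\lambda=0$, the map $\phi$ is constant, and we recover the subordination equations $G_a(\omega_1)=G_b(\omega_2)=1/F$ for $\boxplus$.

**1.5 Application (liberation).** Let $u=u_t$, $t>0$. Its distribution $\rho_t$ is invariant under complex conjugation and satisfies $\rho_s\boxtimes\rho_t=\rho_{s+t}$ and $h_{\rho_t}=\exp(-\frac t2H_{\rho_t})$; see Biane [Bi1]. So $\sigma=\rho_{2t}$, and we may use $H=H_\sigma(\zeta)$ as the third unknown.

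1) The Cauchy transform of $a+u_tbu_t^*$ is $H/(\omega_1+\omega_2-z)$, where
$$
R=(1-e^{-tH}\tilde a\tilde b)^{-1},\qquad \tau(R\tilde a)=\tau(\tilde bR)=0,\qquad 2\tau(R)-1=H.
\tag{1.9}
$$
The solution is unique subject to $\operatorname{Im}\omega_j>\frac12\operatorname{Im}z$, $\phi(L)\subset L$, $\operatorname{Re}H>0$ and $|(H-1)e^{tH}|<|H+1|$. Only the initial pair $(a,b)$ enters (1.9). By (1.8), $\phi$ is the time $t$ map of the Riccati equation $\dot\xi=Q(\xi)$.

2) Let $a,b$ be classically independent, with compactly supported distributions $\mu_1,\mu_2$. Then the traces in (1.9) are integrals against $\mu_1\otimes\mu_2$, and the $t$-free additive convolution is given by
$$
G_{\mu_1*_t\mu_2}(z)=\int G_{\mu_1}\bigl(z-\phi(s)\bigr)\,d\mu_2(s).
$$
In the same way, (1.6) gives $\odot_t$, both on the line and on the circle.

3) Let $\mu_1,\mu_2$ be measures on the circle, both invariant under a rotation of order $k\ge2$. Then Corollary 1.3.2 applies, and gives
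$$\mu_1\odot_t\mu_2=(\mu_1\odot_0\mu_2)\boxtimes\rho_{2t}.$$
For symmetric Bernoulli variables, $(au_tbu_t^*)^2$ therefore has distribution $\rho_{4t}$, in agreement with [BL].

We now come to regularity. For free $a,b$, the atoms of $a+b$ were found by Bercovici and Voiculescu [BV]. Belinschi [Be1, Be2] excluded a singular continuous part and proved boundedness of the density. The next theorem shows that an arbitrarily short liberation is enough for these conclusions, whatever the initial position of $a$ and $b$.

**1.6 Theorem.** *Suppose that every atom of $\mu_u$ has mass less than $1/2$; for instance, let $u=u_t$ with $t>0$. Let $a,b\in\mathcal B$ be selfadjoint and not scalars, put $c=a+ubu^*$, and consider the finite set*
$$\mathcal E=\{\alpha+\beta:\ \mu_a(\{\alpha\})+\mu_b(\{\beta\})\ge1\}.$$

*i) On $\mathbb R\setminus\mathcal E$, the measure $\mu_c$ is absolutely continuous with locally bounded density. In particular, the density is bounded if $\mathcal E=\emptyset$.*

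*ii) For every $\gamma\in\mathbb R$,*
$$\mu_c(\{\gamma\})=\max_{\alpha+\beta=\gamma}\bigl(\mu_a(\{\alpha\})+\mu_b(\{\beta\})-1\bigr)_+ .$$
*Thus the singular part of $\mu_c$ equals that of $\mu_a\boxplus\mu_b$.*

**1.7 Remarks.** 1) The constant $1/2$ cannot be increased. Let $\mu_u(\{s\})=m>1/2$, let $a$ have no atoms, and take $b=-a$. The range projection of $c=(a(u-s)-(u-s)a)u^*$ has trace at most $2(1-m)<1$. So $\mu_c$ has an atom at $0$, although $\mathcal E$ is empty.

2) As for $\boxplus$, our equations are implicit, and they can be solved by iteration (Proposition 2.2). They do not give a linearizing transform. We do not treat unbounded variables, or general polynomials in $a$ and $ubu^*$.

The rest of the paper runs as follows. Section 2 recalls matrix-valued subordination. Section 3 contains the reduction to the even case. Theorem 1.2 and its consequences 1.3–1.5 are proved in Section 4, and Theorem 1.6 in Section 5.

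## 2. Preliminaries

This section is a version, for contractions, of the subordination theory of [Bi2], [BB], [BSTV]. The factorization (2.3) is of the kind introduced by Haagerup [Ha]. We claim no novelty here, and include proofs for completeness. On $M_n(\mathcal A)$ we write $E=\mathrm{id}\otimes\tau$, and we apply $\mathbb E$ entrywise.

**2.1 Lemma.** *Let $T\in M_n(\mathcal A)$ and $\Delta\in M_n(\mathbb C)$ with $\|T\|\,\|\Delta\|<1$. There is a unique $\Omega=:h_T(\Delta)\in M_n(\mathbb C)$ such that*
$$E\bigl[(T-\Omega)(1-\Delta T)^{-1}\bigr]=0.$$
*It is holomorphic in $(T,\Delta)$, and $\|h_T(\Delta)\|\le\|T\|$.*

**Proof.** The matrix $C=E[(1-\Delta T)^{-1}]$ has real part at least $1/2$, so it is invertible. Hence $\Omega=E[T(1-\Delta T)^{-1}]C^{-1}$ is the unique solution, and it is holomorphic.

For $\xi\in\mathbb C^n$, put $v=(1-\Delta T)^{-1}C^{-1}\xi\in L^2(\mathcal A)^n$. Then $v$ has mean $\xi$, and $Tv=\Omega\xi+w$ with $w$ of mean zero. Since $v-\Delta Tv$ is a scalar vector, $v=\xi+\Delta w$. Therefore
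$$\|\Omega\xi\|^2+\|w\|^2=\|Tv\|^2\le\|T\|^2\bigl(\|\xi\|^2+\|\Delta\|^2\|w\|^2\bigr),$$
which gives $\|\Omega\xi\|\le\|T\|\,\|\xi\|$. **QED**

**2.2 Proposition.** *Let $U\in M_n(W^*(u))$ and $D\in M_n(\mathcal B)$, with $\|U\|\le1$ and $\|D\|<1$. There is a unique pair of scalar matrices with $\|\Omega\|\le1$, $\|\Delta\|<1$ and*
$$\Omega=h_U(\Delta),\qquad\Delta=h_D(\Omega).\tag{2.1}$$
*It satisfies*
$$\mathbb E\bigl[U(1-DU)^{-1}\bigr]=\Omega(1-D\Omega)^{-1}.\tag{2.2}$$

**Proof.** The map $h_D\circ h_U$ sends the open unit ball holomorphically into the closed ball of radius $\|D\|$. By the Earle–Hamilton theorem [EH], it has a unique fixed point, to which its iterates converge. If $D$ is replaced by $sD$, with $|s|\,\|D\|<1$, the fixed point is holomorphic in $s$ by Vitali's theorem. So it suffices to prove (2.2) when $\|D\|\le1/6$.

Put $U^\circ=(U-\Omega)(1-\Delta U)^{-1}$ and $D^\circ=(D-\Delta)(1-\Omega D)^{-1}$. Their entries have trace zero, and $\|D^\circ\|\,\|U^\circ\|\le24/25$. We have
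$$(1-\Delta\Omega)^{-1}D^\circ=(1-D\Omega)^{-1}(D-\Delta)(1-\Omega\Delta)^{-1},$$
since both sides equal $D(1-\Omega D)^{-1}-\Delta(1-\Omega\Delta)^{-1}$. Using this, and expanding, one gets
$$1-DU=(1-D\Omega)(1-\Delta\Omega)^{-1}(1-D^\circ U^\circ)(1-\Delta U).\tag{2.3}$$
Also $U(1-\Delta U)^{-1}=(1-\Omega\Delta)^{-1}(\Omega+U^\circ)$. Hence
$$U(1-DU)^{-1}=(1-\Omega\Delta)^{-1}(\Omega+U^\circ)\sum_{k\ge0}(D^\circ U^\circ)^k\,(1-\Delta\Omega)(1-D\Omega)^{-1}.$$
By freeness, $\mathbb E$ annihilates every alternating product of centered elements which contains a letter from $W^*(u)$. Only the term $\Omega$ with $k=0$ survives, and it gives (2.2). **QED**

**2.3 Remark.** The case $n=1$ is the familiar statement about $\boxtimes$ on the circle. For $\zeta\in\mathbb D$, the system
$$\zeta_1=\zeta h_{\mu_2}(\zeta_2),\qquad\zeta_2=\zeta h_{\mu_1}(\zeta_1)\tag{2.4}$$
has a unique solution in $\mathbb D^2$, and $h_{\mu_1\boxtimes\mu_2}(\zeta)=h_{\mu_1}(\zeta_1)h_{\mu_2}(\zeta_2)$.

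## 3. Reduction to the even case

From now on $x,y$ are as in Theorem 1.2, and
$$U=\begin{pmatrix}0&u\\u^*&0\end{pmatrix},\qquad D=\begin{pmatrix}x&0\\0&y\end{pmatrix}.$$
We shall move the solution of (2.1) to off-diagonal matrices. For $p,q\in\mathbb D$, put $A=\operatorname{diag}(q,p)$ and $B=\operatorname{diag}(p,q)$, so that $AB=pq$.

**3.1 Lemma.** *Let $T,\tilde T\in M_2(\mathcal A)$, and let $\Omega,\tilde\Omega,\Delta,\tilde\Delta$ be scalar matrices. Suppose that $\|T\|\le1$, $\|T\|\,\|\Delta\|<1$, and*
$$T(1+A\tilde T)=B+\tilde T,\qquad\Omega(1+A\tilde\Omega)=B+\tilde\Omega,\qquad\Delta(1+B\tilde\Delta)=A+\tilde\Delta.$$
*Then $1-\tilde\Delta\tilde T$ is invertible, and $\Omega=h_T(\Delta)$ if and only if*
$$E\bigl[(\tilde T-\tilde\Omega)(1-\tilde\Delta\tilde T)^{-1}\bigr]=0.$$

**Proof.** The hypotheses give
$$(1-AT)(1+A\tilde T)=(1-\Omega A)(1+\tilde\Omega A)=(1-\Delta B)(1+\tilde\Delta B)=1-pq.$$
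So $1+A\tilde T$, $1-\Omega A$ and $1-\Delta B$ are invertible. The hypotheses also give
$$(1-\Delta T)(1+A\tilde T)=(1-\Delta B)(1-\tilde\Delta\tilde T),\qquad (T-\Omega)(1+A\tilde T)=(1-\Omega A)(\tilde T-\tilde\Omega).$$
Consequently
$$(T-\Omega)(1-\Delta T)^{-1}=(1-\Omega A)(\tilde T-\tilde\Omega)(1-\tilde\Delta\tilde T)^{-1}(1-\Delta B)^{-1},$$
and the outer factors on the right are scalar matrices. **QED**

**3.2 Notations.** For $p,q\in\mathbb D$ and $\alpha,\beta\in\mathbb C$ with $|\alpha\beta|<1$, define $W_{p,q}(\alpha,\beta)$ by
$$W_{p,q}(\alpha,\beta)\begin{pmatrix}1&q\alpha\\p\beta&1\end{pmatrix}=\begin{pmatrix}p&\alpha\\\beta&q\end{pmatrix}.$$
This is the matrix $\Omega$ which corresponds in Lemma 3.1 to $\tilde\Omega=\left(\begin{smallmatrix}0&\alpha\\\beta&0\end{smallmatrix}\right)$. With $\lambda=\alpha\beta$, it equals
$$W_{p,q}(\alpha,\beta)=\frac1{1-pq\lambda}\begin{pmatrix}p(1-\lambda)&\alpha(1-pq)\\\beta(1-pq)&q(1-\lambda)\end{pmatrix}.\tag{3.1}$$
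We also put
$$d(\alpha,\beta)=\frac{(1-|\alpha|^2)(1-|\beta|^2)}{|1-\alpha\beta|^2}=1-\left|\frac{\alpha-\bar\beta}{1-\alpha\beta}\right|^2.$$

**3.3 Lemma.** *1) Every $\Delta\in M_2(\mathbb C)$ with $\|\Delta\|<1$ equals $W_{q,p}(\zeta_2,\zeta_1)$ for unique $p,q,\zeta_1,\zeta_2\in\mathbb D$.*

*2) The number $1-\|W_{p,q}(\alpha,\beta)\|$ has the same sign as $d(p,q)+d(\alpha,\beta)-1$.*

*3) A triple $(p,q,\lambda)\in\mathbb D^3$ is admissible if and only if $(1-|\lambda|)^2/|1-\lambda|^2\ge1-d(p,q)$.*

**Proof.** 1) The two columns of the defining equation are independent. The first says that $\Delta(1,q\zeta_1)^T=(q,\zeta_1)^T$. Let $\pi(s)$ be the product of the two coordinates of $\Delta(1,s)^T$. For $|s|=1$ we have $|\pi(s)|\le\|\Delta\|^2<1$. By Rouché's theorem, $\pi(s)=s$ has exactly one solution in $\mathbb D$. It determines $q$ and $\zeta_1$, with $q\zeta_1=s$. Since $|q|^2+|\zeta_1|^2<1+|q\zeta_1|^2$ and $|q\zeta_1|<1$, both lie in $\mathbb D$. The second column is treated in the same way.

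2) Write $W=W_{p,q}(\alpha,\beta)$. By its definition, $1-W^*W$ is congruent to the Hermitian matrix
$$\begin{pmatrix}(1-|p|^2)(1-|\beta|^2)&(q-\bar p)(\alpha-\bar\beta)\\(\bar q-p)(\bar\alpha-\beta)&(1-|q|^2)(1-|\alpha|^2)\end{pmatrix}.$$
One diagonal entry is positive, so the smaller eigenvalue has the sign of the determinant. The determinant is $|1-pq|^2|1-\alpha\beta|^2\bigl(d(p,q)+d(\alpha,\beta)-1\bigr)$.

3) The image of $\mathbb D$ under $s\mapsto(s-p)/(1-qs)$ is the disc with center $(\bar q-p)/(1-|q|^2)$ and radius $|1-pq|/(1-|q|^2)$. Multiplication by $\lambda$ maps this disc into itself exactly when $|1-\lambda|\,|p-\bar q|\le(1-|\lambda|)\,|1-pq|$. **QED**

In these coordinates, both equations (2.1) can be written down explicitly.

**3.4 Proposition.** *Let $\Delta=W_{q,p}(\zeta_2,\zeta_1)$ be as in Lemma 3.3.1. Then*
$$h_U(\Delta)=W_{p,q}(\lambda_1,\lambda_2),\qquad\text{where }\ \lambda_1=h_{\mu_u}(\zeta_1),\quad\lambda_2=h_{\mu_{u^*}}(\zeta_2).$$

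**Proof.** The relation (1.1), together with $U^2=1$, gives $U(1+AU)=B+U$. Thus Lemma 3.1 applies with $T=\tilde T=U$, and with the off-diagonal matrices $\tilde\Omega,\tilde\Delta$ of 3.2. The matrix $(U-\tilde\Omega)(1-\tilde\Delta U)^{-1}$ has zero diagonal, and its other entries are
$$(u-\lambda_1)(1-\zeta_1u)^{-1},\qquad(u^*-\lambda_2)(1-\zeta_2u^*)^{-1}.$$
Both have trace zero. **QED**

**3.5 Proposition.** *Let $\lambda=\alpha\beta\in\mathbb D$, and suppose that $\Omega=W_{p,q}(\alpha,\beta)$ has norm at most $1$. Let $\zeta_1,\zeta_2\in\mathbb C$ be such that $\zeta_1\zeta_2$, $\alpha\zeta_1$ and $\beta\zeta_2$ lie in $\mathbb D$. The following are equivalent:*

*a) $h_D(\Omega)=W_{q,p}(\zeta_2,\zeta_1)$.*

*b) There is $\zeta\in\mathbb C$ such that $\zeta_1=\zeta\beta$, $\zeta_2=\zeta\alpha$, and (1.4) holds.*

**Proof.** Apply Lemma 3.1 with $p,q$ interchanged, $T=D$ and $\tilde T=\tilde D=\operatorname{diag}(\tilde x,\tilde y)$. It shows that $1-\tilde\Omega\tilde D$ is invertible. Hence $R$ and $R'=(1-\lambda\tilde y\tilde x)^{-1}$ exist. It also shows that a) holds if and only if all entries of
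$$
\begin{pmatrix}\tilde x&-\zeta_2\\-\zeta_1&\tilde y\end{pmatrix}
\begin{pmatrix}R'&\alpha\tilde yR\\\beta\tilde xR'&R\end{pmatrix}
=\begin{pmatrix}(1-\beta\zeta_2)R\tilde x&\alpha\tilde x\tilde yR-\zeta_2R\\\beta\tilde y\tilde xR'-\zeta_1R'&(1-\alpha\zeta_1)\tilde yR\end{pmatrix}
$$
have trace zero. The diagonal entries give the first two equations in (1.4).

Put $\kappa=\tau(\tilde x\tilde yR)$. Since $\tau$ is a trace, $\kappa=\tau(\tilde y\tilde xR')$ and $\tau(R')=\tau(R)=1+\lambda\kappa$. So the other two entries give
$$\alpha\kappa=\zeta_2\tau(R),\qquad\beta\kappa=\zeta_1\tau(R).$$
These equations exclude $\tau(R)=0$, which would force $\lambda\kappa=0$ and $\tau(R)=1$. They therefore say that $\zeta_1=\zeta\beta$ and $\zeta_2=\zeta\alpha$, with $\zeta=\kappa/\tau(R)$. **QED**

This is where the cancellation takes place. The equations (1.4) involve $\alpha$ and $\beta$ only through their product. Moreover, for $(\alpha,\beta)=(\lambda_1,\lambda_2)$, the relations in b) are the equations (2.4) for $\mu_u\boxtimes\mu_{u^*}$.

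## 4. Proof of the conjugation formula

In order to invoke Remark 2.3, we still have to show that $|\zeta|<1$. The next lemma gives this, and its converse direction gives uniqueness.

**4.1 Lemma.** *Let $\zeta_1,\zeta_2\in\mathbb D$, and put $\lambda_1=h_{\mu_u}(\zeta_1)$, $\lambda_2=h_{\mu_{u^*}}(\zeta_2)$, $\lambda=\lambda_1\lambda_2$. Suppose that $(p,q,\lambda)$ is admissible, and that $\zeta\in\mathbb C$ satisfies $\zeta_1=\zeta\lambda_2$, $\zeta_2=\zeta\lambda_1$ and (1.4). Then*
$$\|W_{p,q}(\lambda_1,\lambda_2)\|\le1\iff|\zeta|<1.$$

**Proof.** Note that $|\zeta\lambda|=|\zeta_1\lambda_1|<1$ and $|\zeta^2\lambda|=|\zeta_1\zeta_2|<1$. We vary the factorization $\lambda=\alpha\beta$. The quantity $N=|\alpha|^2+|\beta|^2$ then runs through $[2|\lambda|,\infty)$, and
$$
d(\alpha,\beta)=\ell_0(N):=\frac{1+|\lambda|^2-N}{|1-\lambda|^2},\qquad
d(\zeta\alpha,\zeta\beta)=\ell_1(N):=\frac{1+|\zeta^2\lambda|^2-|\zeta|^2N}{|1-\zeta^2\lambda|^2}.
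$$
We examine the affine function $f=\ell_1-\ell_0$ at three points.

First, define $N_*$ by $\ell_0(N_*)=1-d(p,q)$. By Lemma 3.3.3, $N_*\ge2|\lambda|$, so there is a factorization with $N=N_*$. For this factorization, $\|W_{p,q}(\alpha,\beta)\|=1$ by Lemma 3.3.2. Proposition 3.5 and Lemma 2.1 then give
$$\|W_{q,p}(\zeta\alpha,\zeta\beta)\|=\|h_D(W_{p,q}(\alpha,\beta))\|\le\|D\|<1.$$
By Lemma 3.3.2 again, $\ell_1(N_*)>1-d(p,q)$. That is, $f(N_*)>0$.

Second, put $N_0=|\lambda_1|^2+|\lambda_2|^2$. The self-map $h_{\mu_u}$ of $\mathbb D$ sends $\zeta_1$ to $\lambda_1$ and $\bar\zeta_2$ to $\bar\lambda_2$. The Schwarz–Pick lemma gives $d(\lambda_1,\lambda_2)\ge d(\zeta_1,\zeta_2)$. That is, $f(N_0)\le0$.

Third, put $N_1=1+|\lambda|^2$. Then $N_1>N_0$, $N_1\ge N_*$, and
$$f(N_1)=\frac{(1-|\zeta|^2)(1-|\zeta\lambda|^2)}{|1-\zeta^2\lambda|^2}.$$

If $N_0\le N_*$, then $f$ is increasing, so $f(N_1)>0$ and $|\zeta|<1$. If $N_0>N_*$, then $f$ is strictly decreasing, so $f(N_1)<0$ and $|\zeta|>1$. Finally, by Lemma 3.3.2, the inequality $N_0\le N_*$ is equivalent to $\|W_{p,q}(\lambda_1,\lambda_2)\|\le1$. **QED**

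**4.2 Proof of Theorem 1.2.** *Existence.* Let $(\Omega,\Delta)$ solve (2.1), and write $\Delta=W_{q,p}(\zeta_2,\zeta_1)$ by Lemma 3.3.1. By Proposition 3.4, $\Omega=W_{p,q}(\lambda_1,\lambda_2)$. Put $\lambda=\lambda_1\lambda_2$. Since $\|\Omega\|\le1$, we have
$$\frac{(1-|\lambda|)^2}{|1-\lambda|^2}\ge d(\lambda_1,\lambda_2)\ge1-d(p,q),$$
so $(p,q,\lambda)$ is admissible. Proposition 3.5 provides $\zeta$ such that $\zeta_1=\zeta\lambda_2$, $\zeta_2=\zeta\lambda_1$ and (1.4) hold. Lemma 4.1 gives $|\zeta|<1$, and then Remark 2.3 gives $\lambda=h_\sigma(\zeta)$.

*Uniqueness.* Let $(p,q,\zeta)$ be any solution. Solve (2.4) for $\mu_u$ and $\mu_{u^*}$, and define $\lambda_1,\lambda_2$ as in Lemma 4.1; then $\lambda_1\lambda_2=h_\sigma(\zeta)$. By that lemma, $\Omega=W_{p,q}(\lambda_1,\lambda_2)$ has norm at most $1$. By Proposition 3.5, $\Delta:=h_D(\Omega)$ equals $W_{q,p}(\zeta_2,\zeta_1)$. By Proposition 3.4, $h_U(\Delta)=\Omega$. So $(\Omega,\Delta)$ is the unique solution of (2.1). Lemma 3.3.1 now determines $p,q,\zeta_1,\zeta_2$, and hence $\lambda$. The third equation in (1.4) determines $\zeta$.

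*The formulas.* From (1.2) and (3.1) one checks that
$$\varphi(s)=\Omega_{11}+\Omega_{12}\Omega_{21}\,s\,(1-\Omega_{22}s)^{-1}.$$
By the Schur complement formula, the $(1,1)$ entries of $U(1-DU)^{-1}$ and of $\Omega(1-D\Omega)^{-1}$ are $uyu^*(1-xuyu^*)^{-1}$ and $\varphi(y)(1-x\varphi(y))^{-1}$. Thus (1.5) follows from (2.2).

Multiplying (1.5) on the left by $x$, and using (1.3), we get
$$\mathbb E\bigl[(1-xuyu^*)^{-1}\bigr]=\bigl(1-x\varphi(y)\bigr)^{-1}=\frac{(1+q\lambda\tilde y)\,R\,(1+p\tilde x)}{1-pq}.$$
By (1.4),
$$\tau(R)=\frac1{1-\zeta\lambda}=\frac{H_\sigma(\zeta)+1}2,\qquad\lambda\,\tau(\tilde yR\tilde x)=\frac{H_\sigma(\zeta)-1}2,\tag{4.1}$$
and the two odd terms have trace zero. Taking traces gives (1.6). **QED**

**4.3 Proof of Corollary 1.4.** Put $X=z-a$ and $\xi_1=i\operatorname{Im}z$. The map $g(\xi)=\xi/(\xi-\xi_1)$ sends $L$ onto $\mathbb D$, and $x=(X-\xi_1)X^{-1}$, $y=g(b)$ have norm less than $1$.

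Change the unknowns of Theorem 1.2 by $p=g(z-\omega_1)$ and $1/q=g(\omega_2)$. Then $\phi=g^{-1}\circ\varphi\circ g$. Comparing zeros and poles gives $\tilde y=\gamma\tilde b$ and $\tilde x=\gamma^{-1}\tilde a$ for a scalar $\gamma\ne0$. Such a scalar does not affect (1.4), so existence and uniqueness follow.

For $Y=ubu^*$ and for $Y=\phi(b)$, we have
$$-\xi_1\,g(Y)\bigl(1-x\,g(Y)\bigr)^{-1}=X(X-Y)^{-1}X-X.$$
Since $X$ is an invertible element of $\mathcal B$, (1.5) turns into the first formula in (1.7).

Now $(Y-\xi)(X-Y)^{-1}=(X-\xi)(X-Y)^{-1}-1$. Hence $Q$ is unchanged when $ubu^*$ is replaced by $Y=\phi(b)$. For this $Y$ we have $(Y-z+\omega_1)(Y-\omega_2)^{-1}=\lambda\tilde b$, and the computation behind (1.3) gives
$$(X-Y)^{-1}=-F\,(Y-\omega_2)^{-1}R\,(\omega_1-a)^{-1}=F^{-1}(1-\lambda\tilde b)\,R\,(1-\tilde a).$$
The last expression, with (1.4) and (4.1), gives $G(z)=H_\sigma(\zeta)/F$. The middle one gives
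$$Q(z-\omega_1)=-F\lambda\,\tau(\tilde bR)=0,\qquad Q(\omega_2)=-F\,\tau(R\tilde a)=0.$$
As $F\ne0$ and the leading coefficient of $Q$ is $G(z)$, we obtain (1.8). **QED**

**4.4 Proofs of 1.3 and 1.5.** Part 1) of Corollary 1.3 holds because $u$ enters (1.4), (1.6) and (1.7) only through $\sigma$.

For part 2), take $x=ra$, $y=rb$ and $z=r^2\in\mathbb D$. With $p=q=0$, the triple $(0,0,\lambda)$ is admissible, and the first two equations in (1.4) hold by hypothesis. The third reads $\zeta=z\,h_{\mu_{ab}}(z\,h_\sigma(\zeta))$. By Remark 2.3 it has a solution in $\mathbb D$, with $H_\sigma(\zeta)=H_{\mu_{ab}\boxtimes\sigma}(z)$. Now apply (1.6).

In 1.5 we have $\lambda=e^{-tH}\ne0$, so the third equation in (1.4) is equivalent to $2\tau(R)-1=H$. If $H=H_\sigma(\zeta)$, then $\operatorname{Re}H>0$ and $\zeta=e^{tH}(H-1)/(H+1)$. Conversely, suppose that $\operatorname{Re}H>0$ and that this number $\zeta$ lies in $\mathbb D$. Then $(H-1)/(H+1)$ and $\zeta h_\sigma(\zeta)$ are both fixed points of
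$$\eta\mapsto\zeta\exp\Bigl(-t\,\frac{1+\eta}{1-\eta}\Bigr).$$
This map sends $\mathbb D$ into a smaller disc, so the two coincide and $H=H_\sigma(\zeta)$.

Finally, along $\dot\xi=Q(\xi)$ the ratio $(\xi-z+\omega_1)/(\xi-\omega_2)$ has logarithmic derivative $-FG(z)=-H$. This identifies $\phi$ with the time $t$ map. **QED**

## 5. Atoms and density

In this section, all atoms of $\mu_u$ have mass less than $1/2$. This holds for $\rho_t$, which has no atoms: an atom would give $\operatorname{Re}H_{\rho_t}\to\infty$ along a radius, hence $h_{\rho_t}\to0$ and $H_{\rho_t}\to1$, a contradiction.

The proof of Theorem 1.6 has two steps. Formula (1.8) shows that a large density produces approximate joint eigenvectors of $a$ and $ubu^*$. A dimension count then shows that such vectors require large atoms.

The first lemma is a Cauchy–Schwarz estimate of the kind used for free convolutions in [Be2].

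**5.1 Lemma.** *The function $H_\sigma$ is bounded on $\mathbb D$.*

**Proof.** Let $\zeta_1,\zeta_2$ solve (2.4) for $\mu_u$ and $\mu_{u^*}$, and put $\eta=\zeta h_\sigma(\zeta)$. Then $\zeta_1\zeta_2=\zeta\eta$. Interchanging $u$ and $u^*$ if necessary, we may assume that $|\zeta_1|^2\le|\eta|$.

Put $k(s)=(1-\zeta_1s)^{-1}$ and $I=\int k\,d\mu_u=(1-\eta)^{-1}$. Computing $\operatorname{Re}(2I-1)$ in two ways gives
$$(1-|\zeta_1|^2)\,\|k\|_2^2=(1-|\eta|^2)\,|I|^2,$$
so $\|k\|_2^2\le2|I|^2$.

Choose $\delta>0$ and $\theta<1/2$ such that every disc of radius $\delta$ has $\mu_u$-measure at most $\theta$. Split the integral according to whether $|1-\zeta_1s|<\delta$. We get $|I|\le\sqrt{2\theta}\,|I|+1/\delta$. This bounds $I$, and hence $H_\sigma(\zeta)=2I-1$, independently of $\zeta$. **QED**

The dimension count is in the spirit of Linnell's argument for free groups [L]. For $\xi_1,\xi_2$ in a Hilbert space and a projection $P$, write $S=(\langle\xi_i,\xi_j\rangle)_{i,j}$ and $S_P=(\langle P\xi_i,\xi_j\rangle)_{i,j}$.

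**5.2 Lemma.** *Let $(\mathcal N,\tau)$ be a tracial von Neumann algebra, acting on the first factor of $\mathcal H=L^2(\mathcal N)\otimes\mathcal K$. Let $P$ be the projection onto $1\otimes\mathcal K$. Suppose that $(\xi_1,\xi_2)^T\in\mathcal H^2$ lies in the range of a projection $\Pi\in M_2(\mathcal N)$, and that $S$ is invertible. Then*
$$\operatorname{Tr}(S^{-1}S_P)\le(\operatorname{Tr}\otimes\tau)(\Pi).$$

**Proof.** Enlarging $\mathcal K$ if necessary, choose orthonormal $\theta_1,\theta_2\in\mathcal K$ such that $P\xi_1,P\xi_2$ lie in the span of the $1\otimes\theta_l$. Let $T_0\in M_2(L^2(\mathcal N))$ have as its $(i,l)$ entry the component of $\xi_i$ along $\theta_l$. Put $T=S^{-1/2}T_0$ and $C=E(T)$. Then
$$E(TT^*)\le1,\qquad\operatorname{Tr}(CC^*)=\operatorname{Tr}(S^{-1}S_P).$$
The right support $\Pi'$ of $T$ is that of $T_0=\Pi T_0$, so its trace is at most that of $\Pi$. With the $L^2$ norms of $\operatorname{Tr}\otimes\tau$,
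$$\|C\|_2^2=(\operatorname{Tr}\otimes\tau)(C^*T\,\Pi')\le\|C^*T\|_2\,\|\Pi'\|_2\le\|C\|_2\,\|\Pi'\|_2 .$$
Hence $\|C\|_2^2\le(\operatorname{Tr}\otimes\tau)(\Pi)$. **QED**

**5.3 Proposition.** *Let $e,f\in\mathcal B$ be projections.*

*1) If $\tau(e)+\tau(f)<1$, then $\|e\,ufu^*\|<1$.*

*2) In all cases, $\tau(e\wedge ufu^*)=(\tau(e)+\tau(f)-1)_+$.*

For $u=u_t$, part 2) is due to Voiculescu [V].

**Proof.** 1) We may assume that $\mathcal A$ is the free product of $\mathcal B$ and $\mathcal U=W^*(u)$. Let $\mathcal K_1\subset L^2(\mathcal A)$ be spanned by $1$ and the reduced words which begin in $\mathcal U$. Let $\mathcal K_2$ be spanned by $1$ and those which begin in $\mathcal B$. Then
$$L^2(\mathcal A)=L^2(\mathcal B)\otimes\mathcal K_1=L^2(\mathcal U)\otimes\mathcal K_2,$$
and the projections $P_j$ onto $\mathcal K_j$ satisfy $P_1+P_2\ge1$.

Suppose that $\|euf\|=1$. Choose unit vectors $\xi_n=f\xi_n$ with $eu\xi_n-u\xi_n\to0$. We may assume that $\langle u\xi_n,\xi_n\rangle$ converges to some $s$.

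Consider first the case $|s|<1$. The pair $(\xi_n,eu\xi_n)$ lies in the range of $\operatorname{diag}(f,e)\in M_2(\mathcal B)$. The pair $(\xi_n,u\xi_n)$ lies in the range of the projection $\frac12\left(\begin{smallmatrix}1&u^*\\u&1\end{smallmatrix}\right)\in M_2(\mathcal U)$, whose trace is $1$. The difference of the two pairs tends to $0$, and their Gram matrices have a common invertible limit. Apply Lemma 5.2 to the first pair with $P_1$ and to the second with $P_2$, and add. Since $P_1+P_2\ge1$, the limit gives
$$2\le\tau(e)+\tau(f)+1,$$
a contradiction.

Now let $|s|=1$. Then $(u-s)\xi_n\to0$. So $\xi_n$ lies asymptotically in the ranges of $e$, of $f$, and of the spectral projection of $u$ for any neighborhood of $s$. We have $\|P_1e\|^2=\|P_1eP_1\|=\tau(e)$, and likewise for the other projections. Therefore
$$1\le\limsup_n\bigl(\|P_1\xi_n\|^2+\|P_2\xi_n\|^2\bigr)\le\min(\tau(e),\tau(f))+\mu_u(\{s\})<1,$$
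again a contradiction.

2) If $\tau(e)+\tau(f)\ne1$, apply part 1) to $e,f$ or to $1-e,1-f$. If the sum equals $1$, replace $\mathcal B$ by $\mathcal B\otimes L^\infty[0,1]$ and form the free product with $\mathcal U$. Then $e$ has subprojections $e'<e$ with $\tau(e-e')$ arbitrarily small. By part 1), $e'\wedge ufu^*=0$, so $\tau(e\wedge ufu^*)\le\tau(e-e')$. **QED**

**5.4 Proof of Theorem 1.6.** Write $b'=ubu^*$. For $\operatorname{Im}z>0$, put $K=(z-c)^{-1}$ and
$$g=-\operatorname{Im}G(z)=\operatorname{Im}z\,\|K\|_2^2,\qquad v_z=K/\|K\|_2\in L^2(\mathcal A),\qquad m=\langle b'v_z,v_z\rangle,\qquad\varepsilon=\|(b'-m)v_z\|_2 .$$
The polynomial $Q$ of Corollary 1.4 equals $\tau(b)-\xi+\tau[(b'-\xi)K(b'-\xi)]$. Hence, for real $\xi$,
$$-\operatorname{Im}Q(\xi)=\operatorname{Im}z\,\|(b'-\xi)K\|_2^2=g\bigl((\xi-m)^2+\varepsilon^2\bigr).$$
Thus the symmetric coefficient matrix of $Q$ is $M_1-iM_2$, with $M_1,M_2$ real, $M_2\ge0$ and $\det M_2=g^2\varepsilon^2$. Simultaneous diagonalization shows that $|\det(M_1-iM_2)|\ge\det M_2$. On the other hand, by (1.7) and (1.8), the discriminant of $Q$ is $H_\sigma(\zeta)^2$. We obtain
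$$2g\,\|(b'-m)v_z\|_2\le\sup_{\mathbb D}|H_\sigma|,\qquad\|(z-c)v_z\|_2^2=\frac{\operatorname{Im}z}{g},\tag{5.1}$$
and the supremum is finite by Lemma 5.1.

i) Suppose that $z_n\to\gamma\in\mathbb R$ and $-\operatorname{Im}G(z_n)\to\infty$. Along a subsequence, $m$ converges to some $\beta$. Put $\alpha=\gamma-\beta$. By (5.1),
$$(b'-\beta)v_{z_n}\to0,\qquad(a-\alpha)v_{z_n}\to0.\tag{5.2}$$
Let $e$ and $f$ be the spectral projections of $a$ and $b$ for neighborhoods of $\alpha$ and $\beta$. Then (5.2) gives $\|e\,ufu^*\|=1$. So $\tau(e)+\tau(f)\ge1$, by Proposition 5.3.1. Shrinking the neighborhoods, we find that $\gamma\in\mathcal E$. Hence $\operatorname{Im}G$ is bounded near every real point outside $\mathcal E$, and the Stieltjes inversion formula gives i).

ii) Let $P$ be the spectral projection of $c$ for $\{\gamma\}$. For $\alpha+\beta=\gamma$, let $e_\alpha$ and $f_\beta$ be the spectral projections of $a$ and $b$ for $\{\alpha\}$ and $\{\beta\}$. Clearly $e_\alpha\wedge uf_\beta u^*\le P$.

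If $P\ne0$, take $z_n=\gamma+i/n$. Then $-\operatorname{Im}G(z_n)\to\infty$, and $v_{z_n}$ converges in $L^2$ to a non-zero multiple of $P$. By (5.2), $P\le e_\alpha\wedge uf_\beta u^*$ for one such pair $\alpha,\beta$. So in all cases
$$\tau(P)=\max_{\alpha+\beta=\gamma}\tau(e_\alpha\wedge uf_\beta u^*),$$
and Proposition 5.3.2 gives the stated formula.

By i), the singular part of $\mu_c$ is carried by the finite set $\mathcal E$. The formula for its atoms does not involve $u$, and the theorem applies in particular to a Haar unitary. So this singular part equals that of $\mu_a\boxplus\mu_b$. **QED**
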